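\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\vt}{\vartheta}
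\newcommand{\eps}{\epsilon}
\newcommand{\bg}{\mathbf g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\var}{\operatorname{var}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\renewcommand{\d}{\mathrm d}

\title[Large deviations for the Navier--Stokes--Fourier system]{A full large deviation principle for the three-dimensional Navier--Stokes--Fourier system with thermal noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a large deviation principle with matching bounds for the incompressible Navier--Stokes--Fourier system with thermal noise on the three-dimensional torus, in a joint limit of vanishing noise intensity and correlation length. It holds for every choice of globally admissible weak martingale solutions, and the lower bound is not restricted to a regularity or uniqueness class. The rate function is the lower semicontinuous envelope of the Onsager--Machlup action of smooth paths. We compute it on all energy-conserving paths with bounded temperature, where it contains an additional entropy defect. We also give a sharp criterion for it to agree with the action, and show that every Leray--Hopf solution has rate zero. The main idea is that the Reynolds stress of a coarse-grained flow can be supplied by the noise at negligible cost, once the fluid is heated where this stress is large.
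\end{abstract}

\section{Introduction}

This paper determines the probability of large fluctuations of a \emph{three-dimensional heat-conducting incompressible fluid} driven by \emph{thermal noise}. The velocity $u$ and the temperature $\vt$ on $\T^3=\R^3/\mathbb Z^3$ evolve by
\begin{equation}\label{spde}
\begin{split}
\partial_tu&=\nabla\cdot Du-\Pi\nabla\cdot(u\otimes u)-\Pi\nabla\cdot(\sqrt\vt\circ\xi_1),\qquad \nabla\cdot u=0,\\
\partial_t\vt&=\Delta\vt-\nabla\cdot(u\vt)+|Du|^2-\nabla\cdot(\vt\circ\xi_2)-\sqrt\vt\,Du:\circ\,\xi_1 .
\end{split}
\end{equation}
Here $Du$ is the symmetric gradient and $\Pi$ is the Helmholtz projection. The pair $(\xi_1,\xi_2)$ is a space-time white noise of intensity $2\eps$, with values in symmetric matrices and vectors, mollified in space at scale $\delta$. The parameter $\eps$ plays the role of Boltzmann's constant.

Gess, Sauerbrey and Wu \cite{GSW} constructed global weak martingale solutions of \eqref{spde} and proved weak-strong uniqueness. They motivate the mollification of the noise by the expectation that the large deviations of the white-noise model are recovered as $\eps,\delta\to0$. The formal prediction, in the spirit of macroscopic fluctuation theory \cite{MFT}, is that a path has probability about $e^{-\cA/\eps}$. The \emph{Onsager--Machlup action} $\cA$ is the least value of $\frac14\iint|g|^2+|h|^2$ for which the path solves the \emph{skeleton equation}
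\begin{equation}\label{skel}
\begin{split}
\partial_tu+\Pi\nabla\cdot(u\otimes u-Du+\sqrt\vt\,g)&=0,\\
\partial_t\vt+\nabla\cdot(u\vt-\nabla\vt+\vt h)&=(Du-\sqrt\vt\,g):Du .
\end{split}
\end{equation}
For the isothermal Navier--Stokes equations, the three-dimensional results of \cite{QY,GHW} give matching bounds only on a class of sufficiently regular paths. For \eqref{spde} we obtain a principle without such a restriction. Let $\cI$ be the lower semicontinuous envelope of the action of smooth paths. Our \emph{main results} are the following.
\begin{enumerate}[(A)]
\item If $\eps\delta^{-m}\to0$ for an absolute constant $m$, every family of globally admissible weak martingale solutions satisfies a \emph{full large deviation principle} with good rate function $\cI$: Theorem \ref{thm:ldp}.
\item On energy-conserving paths with bounded temperature, $\cI$ is given by an \emph{explicit formula}, which adds an entropy defect to the action. For these paths the exact exponential rate is obtained in the whole regime $\eps\delta^{-5}\to0$: Theorem \ref{thm:id}.
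\item Every \emph{Leray--Hopf solution} is the velocity of a path of rate zero: Corollary \ref{cor:leray}. On smooth paths, the Onsager--Machlup prediction is correct if and only if a pointwise inequality holds, and this inequality can fail: Corollary \ref{cor:om}.
\end{enumerate}
The proof of (A) gives $m=1700$, which we have not optimized. We do not prove (A) in the whole regime $\eps\delta^{-5}\to0$. For paths that lose energy or have unbounded temperature, we have no formula for $\cI$ other than its definition.

There are three \emph{obstacles}.
\begin{enumerate}[(i)]
\item A change of measure only steers the fluid along paths for which the skeleton equation has a unique weak solution. Such paths must be shown to be dense with convergence of the cost. Mollification produces a Reynolds stress that is small in $L^1$, while the action measures stresses in $L^2$.
\item Bounded action controls $\vt$ only in $L^\infty_tL^1_x$ and $\nabla\log\vt$ in $L^2_{t,x}$. Heat can therefore concentrate, and $\cA$ is not lower semicontinuous.
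\item For the solutions of \cite{GSW}, the term $u\cdot\nabla\sqrt\vt$ is not known a priori to be integrable, so the chain rule is not directly available.
\end{enumerate}
They are overcome by the following \emph{techniques}.
\begin{enumerate}[(i)]
\item A stress $R$ costs $\frac14\iint|R|^2/\vt$, whereas the cost of a change of temperature is measured in $\log\vt$. We add heat in proportion to the Reynolds stress and show that both costs vanish.
\item We realize arbitrary heat sources and sinks by a moving lattice of hot spots. Sources are free, and a sink costs the entropy that it removes.
\item We prove a borderline commutator estimate, which shows that all solutions of \cite{GSW} are renormalized.
\end{enumerate}

\subsection{The noise and weak solutions}
Let $\rho\in C_c^\infty(\R^3)$ be an even probability density and let $K_\delta$ be convolution with $\delta^{-3}\rho(\cdot/\delta)$. Let $W$ be a cylindrical Wiener process on $\cH=L^2(\T^3;\R^{3\times3}_{\rm sym}\times\R^3)$, and put $(\xi_1,\xi_2)=\sqrt{2\eps}\,K_\delta\dot W$. In the notation of \cite{GSW} this means $f_n=\sqrt\eps K_\delta e_n$ and $g_n=\sqrt2f_n$, where $(e_n)$ is the real trigonometric basis. The sums $F_1=\sum f_n^2$ and $F_2=\sum|\nabla f_n|^2$ are constant in space and at most $C\eps\delta^{-5}$.

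\begin{assumption}\label{ass}
The time $T>0$ and smooth initial data $(u_0,\vt_0)$ with $\nabla\cdot u_0=0$ and $\vt_0>0$ are fixed. As $\eps\to0$, we have $\delta=\delta(\eps)\to0$ and $\iota:=\eps\delta^{-5}\to0$.
\end{assumption}

This assumption is in force throughout. Following \cite{GSW}, we use the variables $z=(u,\psi)$ with $\psi=\sqrt{2\vt}$. The energy is $\cE(z)=\frac12\int|z|^2\,\d x$, and $E_0=\cE(z_0)$. With $Q_T=(0,T)\times\T^3$, the path space is
\[
\X=\bigl\{z\in L^1(Q_T):\ \nabla\cdot u=0,\ \psi\ge0,\ \cE(z(t))\le E_0\text{ for a.e. }t\bigr\},
\]
equipped with the $L^1(Q_T)$-distance $d$. It is complete, and its topology is that of $L^p_tL^r_x$ for any $p<\infty$ and $r<2$. A path is \emph{energy-conserving} if $\cE(z(t))=E_0$ for a.e.\ $t$.

In these variables a control $\bg=(g,h)$ acts through the linear operator $\cB(\bg)=(\cB_1(\bg),\cB_2(\bg))$,
\[
\cB_1(\bg)z=-\tfrac1{\sqrt2}\Pi\nabla\cdot(\psi g),\qquad
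\cB_2(\bg)z=-h\cdot\nabla\psi-\tfrac12\psi\nabla\cdot h-\tfrac1{\sqrt2}\,g:Du .
\]
It is skew-symmetric in $L^2(\T^3)$ on pairs with $\nabla\cdot u=0$.

\begin{definition}[Weak solution]\label{def:weak}
A \emph{weak solution} consists of a filtered probability space satisfying the usual conditions and carrying $W$, a progressively measurable $z\in\X$, and a progressively measurable finite measure $q$ on $[0,T]\times\T^3$, such that almost surely:
\begin{enumerate}[(i)]
\item $\nabla z\in L^{7/5}(Q_T)$ and $q\ge A:=(|\nabla\psi|^2+|Du|^2)/\psi$. On $\{\psi=0\}$ the numerator vanishes a.e., and we set $A=0$.
\item For all $t\in[0,T)$, as distributions on $\T^3$,
\begin{equation}\label{weak}
\begin{split}
u(t)&=u_0+\int_0^t\Pi\nabla\cdot(Du-u\otimes u)\,\d t'+N^u(t),\\
\psi(t)&=\psi_0+\int_0^t\bigl(\Delta\psi-\nabla\cdot(u\psi)\bigr)\d t'+q([0,t],\cdot)+N^\psi(t),
\end{split}
\end{equation}
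where $N=(N^u,N^\psi)$ collects the noise and the It\^o corrections:
\[
N(t)=\int_0^t\bigl(\tfrac14F_1\Delta u,\ \tfrac32F_1\Delta\psi-\tfrac34F_2\psi\bigr)\d t'+\sqrt{2\eps}\int_0^t\cB(K_\delta\,\d W)z .
\]
\end{enumerate}
\end{definition}

These are the globally admissible weak martingale solutions of \cite[Definition 1.3]{GSW}, written for the weakly c\`adl\`ag version given by \cite[Lemma 2.1]{GSW}. They exist for all $\eps,\delta>0$ by \cite[Theorem 4.1]{GSW}. For each $\eps$ we fix an arbitrary one and call it $z^\eps$. The probability space may depend on $\eps$.

\subsection{Definition of the rate functions}
\begin{definition}[The action and its envelope]
Let $z\in\X$ be smooth on $\overline{Q_T}$, with $\psi>0$ and $z(0)=z_0$. Then $\cA(z)$ is the infimum of $\frac14\iint|g|^2+|h|^2$ over all smooth $(g,h)$ for which \eqref{skel} holds. For all other $z$ put $\cA(z)=\infty$. Define
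\[
\cI(z)=\lim_{r\to0}\ \inf_{d(z',z)<r}\cA(z').
\]
\end{definition}

We write $s=\log\vt$ and $w=Du/\sqrt\vt$. For smooth paths, the second equation of \eqref{skel} is equivalent to equality with $a=0$ in
\begin{equation}\label{ent}
\partial_ts+u\cdot\nabla s\ \ge\ \Delta s-\nabla\cdot h+|\nabla s|^2-h\cdot\nabla s+|w|^2-g:w-a .
\end{equation}

\begin{definition}[The action with entropy defect]
Let $z\in\X$ satisfy $s\in L^2_tH^1_x$ and $w\in L^2(Q_T)$. Consider $g,h\in L^2(Q_T)$ and a finite measure $a\ge0$ on $[0,T)\times\T^3$. The triple $(g,h,a)$ is \emph{admissible} for $z$ if the first equation of \eqref{skel} and the inequality \eqref{ent} hold in distributions on $[0,T)\times\T^3$, with initial data $(u_0,\log\vt_0)$. Put
\[
\cJ(z)=\inf\Bigl\{\frac14\iint\bigl(|g|^2+|h|^2\bigr)+a\bigl([0,T)\times\T^3\bigr):\ (g,h,a)\text{ admissible for }z\Bigr\},
\]
with $\cJ(z)=\infty$ if there is no admissible triple.
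\end{definition}

\subsection{Proof strategies}\

\smallskip\noindent\textbf{(A) The large deviation principle.}
The lower bound follows from a change of measure and the relative energy of \cite{GSW}. The difficult direction is the upper bound. Conditioned on a rare event, $z^\eps$ solves a controlled equation. We show that a typical sample is then close to a \emph{smooth} solution of \eqref{skel} of essentially no greater cost. To this end we mollify $z^\eps$ at a scale $\ell$ with $\eps\ll\ell\ll\delta$. By convexity, this respects the inequality for $\psi$.

The main error is the Reynolds stress $R$, and its $L^1$-norm is almost $\ell^2$. Suppose that we add the heat $|R|/\lambda$, averaged over a time $\tau$. The stress then costs about $\lambda\iint|R|$, and the heat costs about $(\lambda\tau)^{-1}\iint|R|$. Both are small for $\tau=\ell^{16/5}$ and $\lambda=\ell^{-8/5}$. This is Theorem \ref{thm:cg}.

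\smallskip\noindent\textbf{(B) The explicit formula.}
The same approximation theorem, applied to a fixed path, gives $\cI\le\cJ$. For the converse we pass to the limit in the renormalized inequality for $\log\vt$. The measure $a$ arises as the defect in the weak convergence of $\frac14|\bg|^2$.

\smallskip\noindent\textbf{(C) The consequences.}
These follow from (B) by the construction of a temperature and by convex duality, respectively.

\subsection{Comparison to the literature}\

\smallskip\noindent\textbf{Large deviations of three-dimensional fluids.}
Quastel and Yau \cite{QY} studied large deviations of a lattice gas around the Navier--Stokes equations. The closest work to ours is that of Gess, Heydecker and Wu \cite{GHW}, on the isothermal Landau--Lifshitz--Navier--Stokes equations. They prove an upper bound, and a lower bound on the closure in rate of a weak-strong uniqueness class, which contains $L^4_{t,x}$. They also relate the validity of the lower bound to the energy equality. The skeleton equation is not well posed in the Leray class \cite{ABC}; see \cite{HQSZ} for non-uniqueness without force, from singular data on $\R^3$. Our theorem does not settle the isothermal problem, since its proof uses temperature fluctuations. We know of no earlier large deviation result for \eqref{spde}.

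\smallskip\noindent\textbf{Conservative noise and concentration of energy.}
Fehrman and Gess \cite{FG} proved full large deviation principles for scalar conservative SPDEs through well-posedness of the skeleton equation. Relaxed actions with entropy terms appear for scalar conservation laws in \cite{BBMN,Mar}. Corrections to a predicted rate function due to concentration of energy are known for Kac's model \cite{HeyKac,BBBC}. For pure heat conduction, $\cA$ reduces to the functional of Bertini, Gabrielli and Lebowitz \cite{BGL}. Heydecker \cite{Hey} showed that, in dimension at least three, this functional allows heat to be carried cheaply by moving spikes. He deduced that very irregular paths have finite rate, without proving matching bounds. Proposition \ref{prop:relax} builds on this idea.

\smallskip\noindent\textbf{Other tools.}
The profile of our hot spots is the corrector of Cioranescu and Murat \cite{CM}. Counting unresolved kinetic energy as heat is familiar in turbulence theory \cite{ED}. We also use commutator arguments in the tradition of \cite{DL,CET}, the gradient estimates of Boccardo and Gallou\"et \cite{BG}, and F\"ollmer's entropy bound for the Girsanov drift, cf.\ \cite{Leo}. The variable $\psi$ and the relative energy are due to \cite{GSW}.

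\subsection{Notation}
We write $\int$ and $\iint$ for integrals over $\T^3$ and $Q_T$, and $\|\cdot\|$ for the norm of $L^2(Q_T)$. We put $L^p_tC^\infty_x=\bigcap_mL^p(0,T;C^m(\T^3))$. Constants may depend on $T$, $z_0$ and $\rho$.

Let $\eta$ be the probability density on $\R^3$ proportional to $\exp(-\sqrt{1+|x|^2})$, and let $\eta_\ell$ be the periodization of $\ell^{-3}\eta(\cdot/\ell)$. Then $|\nabla\eta_\ell|\le\ell^{-1}\eta_\ell$ and $|\nabla^j\eta_\ell|\lesssim\ell^{-j}\eta_\ell$. We set $F_\ell=\eta_\ell*F$ and $\var_\ell F=(|F|^2)_\ell-|F_\ell|^2$. Writing covariances as double integrals of increments gives
\begin{equation}\label{var}
|\nabla F_\ell|^2\le\ell^{-2}\var_\ell F,\qquad
\bigl|\nabla^j\bigl((FF')_\ell-F_\ell F'_\ell\bigr)\bigr|\lesssim\ell^{-j}\bigl(\var_\ell F+\var_\ell F'\bigr).
\end{equation}
Moreover,
\begin{equation}\label{var2}
\var_\ell F(x)+|F_\ell(x)-F(x)|^2=\int\eta_\ell(y)\,|F(x-y)-F(x)|^2\,\d y .
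\end{equation}

\section{Properties of controlled weak solutions}\label{sec:2}

Let $\mathbf f$ be a progressively measurable $\cH$-valued process. Put $\fc=\frac14\|\mathbf f\|^2$ and $\bg=(g,h)=K_\delta\mathbf f$, and assume $\E\fc<\infty$. A \emph{controlled solution} is defined as in Definition \ref{def:weak}, with $\int_0^t\cB(\bg)z\,\d t'$ added to the right-hand side of \eqref{weak}. We have
\begin{equation}\label{control}
\tfrac14\|\bg\|^2\le\fc,\qquad \int_0^T\|\bg\|_{C^m}^2\,\d t\lesssim\delta^{-3-2m}\fc .
\end{equation}
Put $S=\sqrt{\psi(A+\psi)}$. Then $|\cB_2(\bg)z|\lesssim\|\bg\|_{C^1}S$ and $\|\cB(\bg)z\|_{H^{-1}}\lesssim\|\bg\|_{C^1}$. The trigonometric basis $(\mathsf e_i)$ of $\cH$ satisfies $\sum_i\|K_\delta\mathsf e_i\|_{C^1}^2\lesssim\delta^{-5}$. Hence, using Doob's inequality for the second bound,
\begin{equation}\label{noise}
\eps\sum_i|\cB_2(K_\delta\mathsf e_i)z|^2\lesssim\iota S^2,\qquad
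\E\sup_t\|N(t)\|_{H^{-2}}^2\lesssim\iota .
\end{equation}
The Cauchy--Schwarz inequality also gives
\begin{equation}\label{jensen}
|\nabla\psi_\ell|^2+|Du_\ell|^2\le\psi_\ell A_\ell,\qquad (S_\ell)^2\le\psi_\ell(A_\ell+\psi_\ell).
\end{equation}

\begin{lemma}[Conditioning]\label{lem:cond}
Let $z$ be a weak solution, and let $O$ be an event of positive probability determined by $z$. There is a measure $\Q\sim\P$ with $\Q(O)\ge1-\eps$, under which $z$ is a controlled solution with $\E_\Q\fc\le-\eps\log\P(O)$.
\end{lemma}

\begin{proof}
Take $\Q=(1-\eps)\P(\cdot\,|\,O)+\eps\P$. Its density process $Z$ satisfies $\eps\le Z\le1/\P(O)$. By the Kunita--Watanabe decomposition, $\d\langle Z,W\rangle=Z_-v\,\d t$ for a predictable $v\in L^2(0,T;\cH)$. By Girsanov's theorem, $W-\int_0^\cdot v\,\d t$ is a cylindrical $\Q$-Wiener process. So $z$ is controlled under $\Q$, with $\mathbf f=\sqrt{2\eps}\,v$.

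Let $\sigma$ be a stopping time for which $\int_0^\sigma\|v\|_\cH^2\,\d t$ is bounded. Put $\Xi=\int_0^\sigma\langle v,\d W\rangle-\frac12\int_0^\sigma\|v\|_\cH^2\,\d t$. Then $\E_\P e^\Xi=1$, and
\[
\tfrac12\E_\Q\int_0^\sigma\|v\|_\cH^2\,\d t=\E_\Q\Xi\le\log\E_\Q e^\Xi\le-\log\P(O).
\]
Let $\sigma$ increase to $T$.
\end{proof}

\begin{proposition}[Renormalized inequality]\label{prop:ren}
Let $z$ be a controlled solution. Then $\E\iint A<\infty$. Let $\beta\in C^2([0,\infty))$ be nondecreasing, with $\beta'(r)$ and $r\beta''(r)$ bounded. Let $\zeta\ge0$ be smooth on $\overline{Q_T}$, put $\nu=1+\frac32F_1$, and define
\begin{align*}
\cD_t={}&\int\zeta(0)\beta(\psi_0)-\int\zeta(t)\beta(\psi(t))+\int_0^t\!\!\int\beta(\psi)\bigl(\partial_t\zeta+\nu\Delta\zeta+u\cdot\nabla\zeta\bigr)\\
&+\int_0^t\!\!\int\zeta\Bigl[\beta'(\psi)\bigl(A+\cB_2(\bg)z\bigr)-\beta''(\psi)|\nabla\psi|^2-C_0\iota\bigl(\beta'(\psi)\psi+|\beta''(\psi)|S^2\bigr)\Bigr].
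\end{align*}
For a suitable constant $C_0$, depending only on $\rho$, the variable $\cD^*=\sup_{t<T}\max(\cD_t,0)$ satisfies
\begin{equation}\label{ren}
\E(\cD^*)^2\le C_0\iota\,\E\int_0^T\Bigl(\int\zeta\beta'(\psi)S\Bigr)^2\d t .
\end{equation}
\end{proposition}

\begin{proof}
Integrate the equation for $\psi$ over $\T^3$. The energy bound, \eqref{control} and \eqref{noise} give $\E\,q([0,T)\times\T^3)<\infty$. Thus $\E\iint A<\infty$ and $\E\int_0^T(\int S)^2\,\d t<\infty$.

We may assume that $\beta''=0$ on some interval $[M,\infty)$. Indeed, replace $\beta'$ by $\beta'\circ\chi$, where $\chi$ is smooth, concave, equal to the identity on a large interval $[0,R]$, and constant beyond $2R$. Since $r\chi'(r)\le\chi(r)$, the bounds on $\beta'$ and $r\beta''$ are preserved. The general case then follows as $R\to\infty$, by dominated convergence and Fatou's lemma.

\emph{Step 1 (It\^o's formula).}
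For each $x$, the process $\psi_\ell(t,x)$ is the sum of a continuous semimartingale and the nondecreasing process generated by the measure $(q-A)_\ell$. As $\beta$ is nondecreasing, the latter contributes nonnegative terms to It\^o's formula for $\beta(\psi_\ell)$, including at its jumps. We drop these terms, multiply by $\zeta$ and integrate in $x$. By \eqref{noise}, \eqref{jensen} and Minkowski's inequality, the martingale part of $\psi_\ell(t,x)$ has quadratic variation density at most $C\iota\,\psi_\ell(A_\ell+\psi_\ell)$.

We obtain $\cD^\ell_t\le\mathcal M^\ell_t$, where $\mathcal M^\ell$ is a martingale with
\[
\langle\mathcal M^\ell\rangle_T\lesssim\iota\int_0^T\Bigl(\int\zeta\beta'(\psi_\ell)S_\ell\Bigr)^2\d t .
\]
Here $\cD^\ell$ is $\cD$ with $\psi$, $A$ and $\cB_2(\bg)z$ mollified and with $\psi_\ell(A_\ell+\psi_\ell)$ in place of $S^2$. The transport term $\beta(\psi)u\cdot\nabla\zeta$ is replaced by
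\begin{equation}\label{transport}
\beta'(\psi_\ell)\nabla\zeta\cdot(u\psi)_\ell+\zeta\beta''(\psi_\ell)\nabla\psi_\ell\cdot(u\psi)_\ell .
\end{equation}

\emph{Step 2 (The limit $\ell\to0$).}
Almost surely $A_\ell\to A$ in $L^1(Q_T)$. By \eqref{jensen} and dominated convergence, $\beta''(\psi_\ell)\nabla\psi_\ell\to\beta''(\psi)\nabla\psi$ in $L^2(Q_T)$. In the same way all terms of $\cD^\ell_t$ converge, except possibly the second term of \eqref{transport}.

In that term we split $u\psi=u\psi1_{\{\psi\le L\}}+u\psi1_{\{\psi>L\}}$ with $L$ large. The first part lies in $L^2(Q_T)$, so its contribution converges to
\[
\int_0^t\!\!\int\zeta\,u\cdot\nabla\bigl(\psi\beta'(\psi)-\beta(\psi)\bigr)=\int_0^t\!\!\int\bigl(\beta(\psi)-\psi\beta'(\psi)\bigr)u\cdot\nabla\zeta .
\]
Together with the first term of \eqref{transport}, this is the transport term of $\cD_t$. For the second part we use $|\nabla\psi_\ell|\le\psi_\ell/\ell$ and Lemma \ref{lem:comm}. For small $\ell$ its contribution is at most
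\[
\frac{C}{\ell}\iint_{\{\psi_\ell\le M\}}\bigl(|u|\psi1_{\{\psi>L\}}\bigr)_\ell\le C\Bigl(1+\iint A\Bigr)^{1/2}\Bigl(\iint_{\{\psi>L/4\}}A\Bigr)^{1/2},
\]
with $C$ independent of $L$ and $\ell$. This tends to zero as $L\to\infty$. Hence $\cD^\ell_t\to\cD_t$ for every $t<T$. Doob's inequality and Fatou's lemma give \eqref{ren}.
\end{proof}

\begin{proposition}[Almost one derivative]\label{prop:besov}
If $\iota$ is small enough, then for every controlled solution there is a random variable $X\ge1$ with $\E X\lesssim\delta^{-5}(1+\E\fc)$ such that
\[
\iint A\le X,\qquad \iint\var_\ell z+\|z_\ell-z\|^2\le X\ell^{39/20}\quad\text{for all }\ell\in(0,1).
\]
\end{proposition}

\begin{proof}
Let $p=59/30$. Apply Proposition \ref{prop:ren} with $\zeta=1$, $\beta(0)=0$ and $\beta'(r)=(1+L\tanh(r/L))^{p-1}$. Then $0\le r\beta''\le(p-1)\beta'$. The integrals $\int\beta(\psi)$ and $\int\beta'(\psi)\psi$ are bounded in terms of $E_0$.

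By Young's inequality, $|\cB_2(\bg)z|\le\frac1{120}A+C(1+\|\bg\|_{C^1}^2)\psi$. For small $\iota$, the square bracket in $\cD_t$ is therefore at least
\[
\tfrac1{60}\beta'(\psi)A-C(1+\|\bg\|_{C^1}^2)\beta'(\psi)\psi .
\]
Thus $X_L=\iint\beta'(\psi)A$ satisfies $X_L\lesssim1+\delta^{-5}\fc+\cD^*$. By \eqref{ren} and Cauchy--Schwarz, $\E(\cD^*)^2\lesssim1+\E X_L$, and $\E X_L$ is finite. We absorb this term and let $L\to\infty$. With $\phi=1+\psi$, this gives
\[
\E X'\lesssim\delta^{-5}(1+\E\fc),\qquad X':=1+\iint\phi^{p-1}A .
\]

Since $|\nabla\phi^{p/2}|^2\lesssim\phi^{p-1}A$, the H\"older and Sobolev inequalities yield
\[
\iint\phi^{p+4/3}\le\int_0^T\|\phi\|_{L^{3p}}^p\|\phi\|_{L^2}^{4/3}\,\d t\lesssim X'.
\]
Let $r=99/50$, so that $(2-p)r/(2-r)=p+4/3$. Young's inequality gives $|\nabla\psi|^r+|Du|^r\lesssim\phi^{p-1}A+\phi^{p+4/3}$. By Korn's inequality, $\iint|\nabla z|^r\lesssim X'$. Finally, the embedding $W^{1,r}\subset H^{5/2-3/r}$ and the energy bound imply
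\[
\|z(t,\cdot-y)-z(t)\|_{L^2}^2\lesssim\|z(t,\cdot-y)-z(t)\|_{L^2}^r\lesssim|y|^{5r/2-3}\|\nabla z(t)\|_{L^r}^r .
\]
As $5r/2-3=39/20$, the claim follows from \eqref{var2} with $X=CX'$.
\end{proof}

\section{Approximation by smooth paths}\label{sec:3}

This section is deterministic. It is convenient to use the fluxes $G=\sqrt\vt\,g$ and $H=\vt h$, and to allow heat sources. We consider
\begin{gather}
\partial_tu+\Pi\nabla\cdot(u\otimes u-Du+G)=0,\qquad u(0)=u_0,\label{mom}\\
f:=\partial_t\vt+\nabla\cdot(u\vt-\nabla\vt+H)-(Du-G):Du\ \ge\ -a\vt,\qquad \vt(0)\ge\vt_0 .\label{heat}
\end{gather}
Condition \eqref{heat} is understood against nonnegative test functions in $C_c^\infty([0,T)\times\T^3)$, with initial datum $\vt_0$. We call $f$ the \emph{heat source}.

A \emph{relaxed path} is a solution of \eqref{mom}--\eqref{heat} with $\nabla\cdot u=0$, $\inf\vt>0$ and
\[
u,\vt\in L^\infty_tC^\infty_x,\qquad G,H\in L^2_tC^\infty_x,\qquad 0\le a\in L^1(Q_T).
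\]
Its \emph{cost} is
\[
\cC(\vt,G,H,a)=\iint\Bigl(\frac{|G|^2}{4\vt}+\frac{|H|^2}{4\vt^2}+a\Bigr).
\]
A sequence $z_j$ in $L^1(Q_T)$ is \emph{attainable at cost} $c_j$ if there are $\tilde z_j\in\X$ with $\|\tilde z_j-z_j\|_{L^1(Q_T)}\to0$ and $\cA(\tilde z_j)\le c_j+o(1)$.

\begin{theorem}[Coarse-graining]\label{thm:cg}
Let $\ell$ run through a sequence tending to zero. For each $\ell$, let $u$ be divergence-free with $\frac12\int|u(t)|^2\le E_0$. Let $\Theta,Y\in L^\infty_tC^\infty_x$, $G,H\in L^2_tC^\infty_x$ and $0\le a\in L^1(Q_T)$. All of these may depend on $\ell$. Assume that
\begin{enumerate}[(i)]
\item $\iint\var_\ell u\le\ell^{19/10}$, $\ \Theta\ge\ell^{1/20}$ and $\sup_t\|Y\|_{C^1}\le\ell$;
\item $u_\ell(t)=u_0+Y(t)-\int_0^t\Pi\nabla\cdot\bigl((u\otimes u)_\ell-Du_\ell+G\bigr)\d t'$;
\item $(u_\ell,\Theta,G,H,a)$ satisfies \eqref{heat};
\item $\esssup_t\int(\frac12|u_\ell|^2+\Theta)\le E_0+o(1)$, and $\cC(\Theta,G,H,a)$ is bounded.
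\end{enumerate}
Then $(u_\ell,\sqrt{2\Theta})$ is attainable at cost $\cC(\Theta,G,H,a)$.
\end{theorem}

We first treat the case without Reynolds stress.

\subsection{Heat sources and sinks}
Consider a smooth relaxed path with $\vt(0)=\vt_0$. Dividing \eqref{heat} by $\vt$ gives \eqref{ent}. Integrating it and using Young's and Jensen's inequalities, we find
\begin{equation}\label{apriori}
\int s_0-\cC\le\int s(t)\le\log\int\vt(t),\qquad
\|\nabla s\|^2+\|w\|^2\le2\int\bigl(s(T)-s_0\bigr)+4\cC .
\end{equation}
Moreover, $\frac{\d}{\d t}\cE=\int f$. If $f=0$, the path conserves energy and solves \eqref{skel}, so that $\cA\le\cC$.

\begin{proposition}\label{prop:relax}
Consider a sequence of relaxed paths with bounded costs $\cC_j$ and $\esssup_t\cE(z_j(t))\le E_0+o(1)$. Then $z_j=(u_j,\sqrt{2\vt_j})$ is attainable at cost $\cC_j$.
\end{proposition}

\begin{proof}
We modify each path three times. Each modification changes $z_j$ by $o(1)$ in $L^1(Q_T)$ and increases the cost by at most $o(1)$. We omit the index $j$.

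\emph{Step 1 (Smoothing in time).}
The constant path $(u_0,\vt_0)$ satisfies \eqref{mom}--\eqref{heat} with $f=0$, for the fluxes
\[
G_0=Du_0-u_0\otimes u_0,\qquad H_0=\nabla\vt_0-u_0\vt_0+\tfrac12|u_0|^2u_0 .
\]
Use it, with $a=0$, to extend the given path to negative times. Let a bar denote convolution in time with a smooth probability density supported in $(\varrho,2\varrho)$. Consider $(\bar u,\bar\vt)$ with the fluxes
\[
G'=\bar G+\overline{u\otimes u}-\bar u\otimes\bar u,\qquad H'=\bar H+\overline{u\vt}-\bar u\bar\vt .
\]
This path is smooth and satisfies \eqref{mom}. Its heat source obeys
\[
f\ge-\overline{a\vt}+\overline{(Du-G):Du}-(D\bar u-G'):D\bar u .
\]
As $\varrho\to0$, we have $(G',H')\to(G,H)$ in $L^2$, and the right-hand side tends to $-a\vt$ in $L^1$. The temperature stays bounded above and below. By convexity, the energy bound is preserved. We may therefore assume that the path is smooth, that $a=f^-/\vt$, and that it is the constant path with $f=0$ on some interval $[0,2t_0]$.

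\emph{Step 2 (A reserve of energy).}
Let $\kappa=\sup_t\cE-E_0=o(1)$. By \eqref{apriori}, $\int\vt(t)\ge c_0$ for a constant $c_0>0$ independent of $j$. Let $\lambda(t)$ be smooth and nonincreasing, equal to $1$ on $[0,t_0]$ and to $1-\kappa/c_0$ on $[2t_0,T]$. Replace $(\vt,H)$ by $(\lambda\vt-bt^2,\lambda H)$, with $b>0$ small. The new heat source is
\[
\lambda f+\lambda'\vt-2bt-(1-\lambda)(Du-G):Du .
\]
By \eqref{apriori}, $\iint|(Du-G):Du|/\vt$ is bounded uniformly in $j$. So the cost grows by $O(\kappa)$, plus a term that vanishes as $b\to0$. We may thus assume that
\begin{equation}\label{reserve}
f=-2bt\ \text{ on }[0,t_0]\times\T^3,\qquad E_0-\cE(t)=-\int_0^t\!\!\int f>0\ \text{ for }t\in(0,T].
\end{equation}

\emph{Step 3 (A moving lattice of hot spots).}
We now fix the path and remove $f$. In this step, constants may depend on the path. For $V\in\R^3$, let
\[
\mu(t,x)=-\int_0^tf\bigl(t',x-(t-t')V\bigr)\,\d t',\qquad\text{so that}\quad(\partial_t+V\cdot\nabla)\mu=-f .
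\]
Let $|V|\to\infty$ in a direction with rationally independent components. By the Riemann--Lebesgue lemma applied to each Fourier mode, $\mu\to E_0-\cE(t)$ uniformly. On $[0,t_0]$ we have $\mu=bt^2$. By \eqref{reserve} we can fix $V$ such that $\mu\ge0$ and $|\nabla\mu|\le C\mu$.

Fix $\gamma>0$ and put $c=t\sqrt{(f/t)^2+\gamma^2}$. This function is smooth and vanishes at $t=0$. It satisfies $|f|\le c\le|f|+\gamma T$ and $|\nabla c|\le Cc$.

Let $\Gamma\ge0$ be a Green function of the torus, so that $\Gamma_r=\eta_r*\Gamma$ solves $\Delta\Gamma_r=1-\eta_r$. For $n\in\mathbb N$ put $r=n^{-5}$ and $y=n(x-tV)$. Define
\[
\theta^+=n^{-2}c\,\Gamma_r(y)+\mu\,\eta_r(y),\qquad e(t)=\int(\theta^+-\mu),\qquad \theta=\theta^+-e,\qquad\tilde\vt=\vt+\theta .
\]
Integration by parts gives $e=n^{-2}\int(c-\Delta\mu)\Gamma_r(y)=O(n^{-2})$. So $\tilde\vt$ is smooth and positive for large $n$, and $\tilde\vt(0)=\vt_0$. We keep $u$ and $G$, and set
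\begin{align*}
\tilde H&=H+\nabla\theta+(V-u)\theta-n^{-1}f\,(\nabla\Gamma_r)(y)-\nabla\Delta^{-1}\Xi,\\
\Xi&=n^{-2}(\partial_tc+V\cdot\nabla c)\,\Gamma_r(y)-n^{-1}\nabla f\cdot(\nabla\Gamma_r)(y),
\end{align*}
where $\Delta^{-1}$ annihilates constants. The heat source of $(u,\tilde\vt,G,\tilde H)$ equals
\[
f+(\partial_t+V\cdot\nabla)\theta-f\bigl(1-\eta_r(y)\bigr)-n^{-1}\nabla f\cdot(\nabla\Gamma_r)(y)-\Xi+\int\Xi\ =\ \int\Xi-e' .
\]
It is thus constant in space. Its integral is $\int f+\frac{\d}{\d t}\int\mu=0$, so it vanishes. The new path therefore solves \eqref{skel}.

It remains to compute its cost as $n\to\infty$. By subadditivity, $\int\eta_r^\alpha\lesssim r^{3(1-\alpha)}$ for $\alpha\in(0,1)$. Hence $\sqrt{\theta^+}\to0$ in $L^1$. It follows that $\sqrt{2\tilde\vt}\to\psi$ in $L^1$, and that $G/\sqrt{\tilde\vt}\to G/\sqrt\vt$ and $H/\tilde\vt\to H/\vt$ in $L^2$. Next,
\[
\tilde H-H=n^{-1}(c-f)(\nabla\Gamma_r)(y)+n\mu\,(\nabla\eta_r)(y)+O(\theta^++n^{-2})-\nabla\Delta^{-1}\Xi .
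\]
After division by $\tilde\vt$, the last three terms tend to zero in $L^2(Q_T)$, for the following reasons.
\begin{itemize}
\item The squared norm of the first is at most $Cn^2r^{-2}\int\min(1,\eta_r)^2\le Cn^2r^{-2}\int\eta_r^{1/6}\le Cn^2r^{1/2}$.
\item The quotient $\theta^+/\tilde\vt$ is bounded and tends to zero in measure.
\item Since $\Gamma\in W^{1,6/5}$, we have $\|\nabla\Delta^{-1}\Xi\|_{L^2}\lesssim\|\Xi\|_{L^{6/5}}\lesssim n^{-1}$ at each time.
\end{itemize}
The remaining term $J_n=n^{-1}(c-f)(\nabla\Gamma_r)(y)/\tilde\vt$ tends to zero in $L^1$, so its product with the bounded function $H/\vt$ is negligible. For constants $\vt_*,c_*>0$, integration by parts gives
\[
\int\frac{n^{-2}|\nabla\Gamma_r|^2}{(\vt_*+c_*n^{-2}\Gamma_r)^2}\,\d y=\frac1{c_*}\int\frac{1-\eta_r}{\vt_*+c_*n^{-2}\Gamma_r}\,\d y\le\frac1{c_*\vt_*}.
\]
We apply this at each time $t>0$ on each periodicity cell of side $1/n$, with $\vt_*$ and $c_*$ the minima of $\vt-e$ and $c$ on the cell. As $f/t$ and $c/t$ are smooth and $c/t\ge\gamma$, we obtain
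\[
\limsup_{n\to\infty}\tfrac14\|J_n\|^2\le\iint\frac{(c-f)^2}{4c\,\vt}\le\iint\frac{c-f}{2\vt}\le\iint\frac{f^-}{\vt}+\frac{\gamma T^2}{2\inf\vt}.
\]
Choose first $\gamma$ small and then $n$ large. The action of the new path is then at most $\cC+o(1)$.
\end{proof}

\subsection{Removal of the Reynolds stress}

\begin{proof}[Proof of Theorem \ref{thm:cg}]
We construct relaxed paths to which Proposition \ref{prop:relax} applies. Let $R=(u\otimes u)_\ell-u_\ell\otimes u_\ell$ and $k=\var_\ell u$. The stress $R$ has no useful regularity in time, so we average it over the time $\tau=\ell^{16/5}$:
\[
\bar R(t)=\frac1\tau\int_0^te^{-(t-t')/\tau}R(t')\,\d t',\qquad
\bar k(t)=\frac1\tau\int_0^Te^{-|t-t'|/\tau}k(t')\,\d t' .
\]
Then $\tau\partial_t\bar R=R-\bar R$ and $\bar R(0)=0$. By \eqref{var}, the energy bound and (i),
\begin{gather*}
|\nabla^j\bar R|+|\nabla^j\bar k|\lesssim\ell^{-j}\bar k,\qquad|\partial_t\bar k|\le\bar k/\tau,\\
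\bar k+|u_\ell|^2\lesssim\ell^{-3},\qquad\sup_t\int\bar k\lesssim1,\qquad\iint\bar k\lesssim\ell^{19/10}.
\end{gather*}
Put $v_1=\tau\Pi\nabla\cdot\bar R$. We have $\|\bar k\|^2\lesssim\ell^{-11/10}$ and $\sup_t\|\bar k\|_{L^2}\lesssim\ell^{-3/2}$. Using $H^2\subset L^\infty$ for the last bound, we get
\begin{equation}\label{v1}
\|v_1\|^2\lesssim\ell^{33/10},\qquad\|\nabla v_1\|^2\lesssim\ell^{13/10},\qquad\sup_t\|v_1\|_{L^2}\lesssim\ell^{7/10},\qquad|v_1|\lesssim\ell^{-3/2}.
\end{equation}
Let $v=v_1-Y$, which is divergence-free by (ii), and let $\mu=\ell^{8/5}\bar k$. Define
\begin{align*}
\tilde u&=u_\ell+v,&\tilde G&=G+\bar R+Dv-u_\ell\otimes v-v\otimes u_\ell-v\otimes v,\\
\tilde\Theta&=\Theta+\mu,&\tilde H&=H+\nabla\mu-u_\ell\mu-v\tilde\Theta .
\end{align*}
By (ii), the pair $(\tilde u,\tilde G)$ solves \eqref{mom}. Also $\tilde u\tilde\Theta-\nabla\tilde\Theta+\tilde H=u_\ell\Theta-\nabla\Theta+H$. So by (iii), \eqref{heat} holds for the new path with
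\[
\tilde a=a+\frac{|\partial_t\mu|+\bigl|(D\tilde u-\tilde G):D\tilde u-(Du_\ell-G):Du_\ell\bigr|}{\tilde\Theta}.
\]

We estimate the changes in the cost. The added heat makes the Reynolds stress cheap:
\[
\iint\frac{|\bar R|^2}{\tilde\Theta}\lesssim\ell^{-8/5}\iint\bar k\lesssim\ell^{3/10}.
\]
By \eqref{v1} and (i), the other terms of $\tilde G-G$ have squared $L^2$-norm $O(\ell^{3/10})$. As $\tilde\Theta\ge\ell^{1/20}$, it follows that
\begin{equation}\label{Gdiff}
\iint\frac{|\tilde G-G|^2+|Dv|^2}{\tilde\Theta}\lesssim\ell^{1/4}.
\end{equation}
The heat itself is cheap as well. We have $\mu\le\tilde\Theta$ and $\iint\mu/\tilde\Theta\lesssim\ell^{8/5+19/10-1/20}=\ell^{69/20}$. Therefore
\[
\iint\frac{|\tilde H-H|^2}{\tilde\Theta^2}+\iint\frac{|\partial_t\mu|}{\tilde\Theta}\lesssim\bigl(\ell^{-3}+\tau^{-1}\bigr)\iint\frac\mu{\tilde\Theta}+\|v\|^2\lesssim\ell^{1/4}.
\]
Finally, $\iint|Du_\ell|^2/\tilde\Theta\le\ell^{-3/20}$ by \eqref{var} and (i), and $\iint|G|^2/\tilde\Theta$ is bounded. By \eqref{Gdiff} and Cauchy--Schwarz, the last term of $\tilde a$ has integral $O(\ell^{1/8-3/40})=O(\ell^{1/20})$.

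Since $\tilde\Theta\ge\Theta$, we conclude that $\cC(\tilde\Theta,\tilde G,\tilde H,\tilde a)\le\cC(\Theta,G,H,a)+o(1)$. Moreover, $\sup_t(\|v\|_{L^2}+\int\mu)\to0$. Hence the new paths have energy at most $E_0+o(1)$, and their $L^1$-distance from $(u_\ell,\sqrt{2\Theta})$ tends to zero. Proposition \ref{prop:relax} completes the proof.
\end{proof}

\section{The large deviation principle}\label{sec:4}

\begin{theorem}[Full large deviation principle]\label{thm:ldp}
Let Assumption \ref{ass} hold and let $(z^\eps)$ be any family of weak solutions. The function $\cI$ has compact sublevel sets in $\X$, and for every open $U\subset\X$,
\begin{equation}\label{LB}
\liminf_{\eps\to0}\eps\log\P(z^\eps\in U)\ge-\inf_U\cI .
\end{equation}
If in addition $\eps\delta^{-m}\to0$ for $m=1700$, then for every closed $F\subset\X$,
\begin{equation}\label{UB}
\limsup_{\eps\to0}\eps\log\P(z^\eps\in F)\le-\inf_F\cI .
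\end{equation}
\end{theorem}

By the contraction principle, the velocity alone then also satisfies a full large deviation principle.

\subsection{Compactness}
We show that $\{\cA\le M\}$ is relatively compact in $\X$. This suffices, because $\{\cI\le M\}$ is closed and lies in the closure of $\{\cA\le M+1\}$.

On $\{\cA\le M\}$, the estimate \eqref{apriori} bounds $s$ in $L^2_tH^1_x$ and $w$ in $L^2(Q_T)$. Equality in \eqref{ent} bounds $\partial_ts$ in $L^1_tH^{-2}_x$. By the Aubin--Lions--Simon lemma \cite{Sim}, $s$ is relatively compact in $L^2(Q_T)$. Together with the energy bound, this makes $\psi$ relatively compact in $L^1(Q_T)$.

Further, $Du=\sqrt\vt\,w$ is bounded in $L^2_tL^1_x$, and $\partial_tu$ is bounded in $L^2_tH^{-3}_x$. We have $u-\int u=2\Delta^{-1}\nabla\cdot Du$. This is a convolution with an integrable kernel, and hence a compact operator on $L^1(\T^3)$. The same lemma shows that $u$ is relatively compact in $L^1(Q_T)$.

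\subsection{Proof of the lower bound}
Let $\tilde z=(V,\Phi)\in U$ be a smooth solution of \eqref{skel} with smooth control $\bg$. By the definition of $\cI$, it suffices to bound the left-hand side of \eqref{LB} from below by $-\frac14\|\bg\|^2$. Define $\Q$ by
\[
\frac{\d\Q}{\d\P}=\exp\Bigl(\frac1{\sqrt{2\eps}}\int_0^T\langle\bg,\d W\rangle-\frac{\|\bg\|^2}{4\eps}\Bigr).
\]
Under $\Q$, the logarithm of this density is Gaussian with mean $\|\bg\|^2/(4\eps)$ and variance $O(1/\eps)$. It is therefore enough to prove that $z=z^\eps\to\tilde z$ in $\Q$-probability.

Under $\Q$, the process $z$ is a controlled solution with control $K_\delta\bg$. The smooth path solves
\[
\partial_t\tilde z=\Bigl(\Pi\nabla\cdot(DV-V\otimes V),\ \Delta\Phi-V\cdot\nabla\Phi+\frac{|\nabla\Phi|^2+|DV|^2}\Phi\Bigr)+\cB(\bg)\tilde z ,
\]
and it conserves energy. Hence $\frac12\int|z-\tilde z|^2\le2E_0-\int z\cdot\tilde z$. As in \cite[Section 3]{GSW}, we test the equation for $z$ with $\tilde z$ and the equation for $\tilde z$ with $z$. The dissipative terms have a sign, because $q\ge A$ and
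\[
\Phi A+\frac\psi\Phi\bigl(|\nabla\Phi|^2+|DV|^2\bigr)\ge2\nabla\psi\cdot\nabla\Phi+2Du:DV .
\]
The convective terms add up to $\int(z-\tilde z)\cdot((u-V)\cdot\nabla)\tilde z$. By skew-symmetry, the control terms add up to $\int z\cdot\cB(\bg-K_\delta\bg)\tilde z$. We integrate the term containing $N$ by parts in time. Altogether,
\[
\int|z(t)-\tilde z(t)|^2\le C\int_0^t\!\!\int|z-\tilde z|^2+C\sup_t\|\bg-K_\delta\bg\|_{C^1}+C\sup_t\|N\|_{H^{-2}},
\]
where $C$ depends on $\tilde z$. Gr\"onwall's lemma and \eqref{noise} give the convergence.

\subsection{Proof of the upper bound}
Suppose that $-\eps\log\P(z^\eps\in F)\to c<\infty$ along a sequence $\eps\to0$, and fix $\gamma>0$. We will find a point of $F$ at which $\cI\le c+\gamma$. This proves \eqref{UB}.

\emph{Step 1 (Choice of a sample).}
Apply Lemma \ref{lem:cond} to the event $\{z^\eps\in F\}$. Then $\E_\Q\fc\le c+o(1)$. By Markov's inequality, $\Q(\fc\le c+\gamma)$ stays bounded away from zero.

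Put $\ell=\eps^{1/17}$. The scaling assumption says that $\delta^{-5}\ell^{1/20}\to0$. By Proposition \ref{prop:besov}, $\Q(X\le\ell^{-1/20})\to1$. Mollification maps $H^{-2}$ to $H^4\subset C^2$ with norm $O(\ell^{-6})$, and $\iota\ell^{-16}=\ell\delta^{-5}\to0$. So by \eqref{noise}, $\Q(\sup_t\|N_\ell\|_{C^2}\le\ell^2)\to1$.

For each small $\eps$ in the sequence, we can therefore select one sample $(z,q,\bg,N)$ which satisfies the controlled equations and
\begin{equation}\label{sample}
\begin{gathered}
z\in F,\qquad\tfrac14\|\bg\|^2\le c+\gamma,\qquad\sup_t\|N_\ell\|_{C^2}\le\ell^2,\\
\iint A\le\ell^{-1/20},\qquad\iint\var_\ell z+\|z_\ell-z\|^2\le\ell^{19/10},\qquad\|\bg\|_{L^2_tC^2_x}\lesssim\ell^{-7/200}.
\end{gathered}
\end{equation}
The last bound comes from \eqref{control}. By \eqref{var}, we also have $\|\nabla z_\ell\|\le\ell^{-1/20}$.

\emph{Step 2 (The coarse-grained path).}
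Define
\begin{gather*}
\Psi=\psi_\ell-N^\psi_\ell+\ell^2,\qquad\Theta=\tfrac12\Psi^2+\ell^{1/20},\qquad Y=N^u_\ell+(u_0)_\ell-u_0,\\
G=\tfrac1{\sqrt2}(\psi g)_\ell,\qquad H=\tfrac12\Psi^2h .
\end{gather*}
Then $\Psi\ge\psi_\ell$, and $\Psi-\psi_\ell$ and $Y$ are $O(\ell^2)$ in $C^2$, uniformly in time. For small $\ell$, conditions (i) and (ii) of Theorem \ref{thm:cg} and the energy bound in (iv) hold.

The function $\Psi$ is the sum of an absolutely continuous and a nondecreasing function of time, and
\[
\partial_t\Psi\ge\Delta\psi_\ell-\nabla\cdot(u\psi)_\ell+(\cB_2(\bg)z)_\ell+A_\ell .
\]
We multiply by $\Psi\ge0$ and use $\Psi A_\ell\ge|\nabla\psi_\ell|^2+|Du_\ell|^2$, which follows from \eqref{jensen}. The heat source of $(u_\ell,\Theta,G,H)$ then satisfies $f\ge\Psi r_1+r_2$, where
\begin{align*}
r_1&=\Delta(\psi_\ell-\Psi)+\nabla\cdot\bigl(u_\ell\Psi-(u\psi)_\ell\bigr)+(\cB_2(\bg)z)_\ell-\cB_2(\bg)(u_\ell,\Psi),\\
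r_2&=|\nabla\psi_\ell|^2-|\nabla\Psi|^2+\bigl(G-\tfrac1{\sqrt2}\Psi g\bigr):Du_\ell .
\end{align*}
The initial datum of $\Theta$ is $\frac12((\psi_0)_\ell+\ell^2)^2+\ell^{1/20}$, which exceeds $\vt_0$ for small $\ell$. So (iii) holds with $a=(\Psi|r_1|+|r_2|)/\Theta$.

\emph{Step 3 (The cost).}
We use the elementary bound $\|(\phi\,\phi')_\ell-\phi\,\phi'_\ell\|_{L^p}\lesssim\ell\|\nabla\phi\|_{L^\infty}\|\phi'\|_{L^p}$. We also use that $\nabla\psi$, $Du$ and $\psi$ have $L^2_tL^1_x$-norm $O((1+\iint A)^{1/2})$. With \eqref{var} and \eqref{sample}, this gives
\begin{gather*}
\iint|r_1|\lesssim\ell^2+\ell^{-1}\iint\var_\ell z+\ell\,\|\bg\|_{L^2_tC^2_x}\,\ell^{-1/40}\lesssim\ell^{9/10},\\
\bigl\|G-\tfrac1{\sqrt2}\Psi g\bigr\|\lesssim\ell^{1-7/200},\qquad\iint|r_2|\lesssim\ell^{9/10}.
\end{gather*}
Since $\Theta\ge\ell^{1/20}$ and $\Theta\ge\frac12\Psi^2$, we obtain
\[
\iint a\to0,\qquad\|G/\sqrt\Theta\|\le\|g\|+o(1),\qquad\|H/\Theta\|\le\|h\| .
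\]
Hence $\cC(\Theta,G,H,a)\le c+\gamma+o(1)$. Moreover, $(u_\ell,\sqrt{2\Theta})-z\to0$ in $L^1(Q_T)$.

Theorem \ref{thm:cg} now provides paths $\tilde z$ with $d(\tilde z,z)\to0$ and $\cA(\tilde z)\le c+\gamma+o(1)$. By compactness, a subsequence converges. Its limit lies in the closed set $F$, and $\cI\le c+\gamma$ there. This completes the proof of Theorem \ref{thm:ldp}.\qed

\section{Identification of the rate function}\label{sec:5}

\begin{theorem}[Explicit rate]\label{thm:id}
Let Assumption \ref{ass} hold, with no further scaling condition, and let $z\in\X$.
\begin{enumerate}[(a)]
\item If $(g,h,a)$ is admissible for $z$, and $\nabla u$ and $\sqrt\vt\,g$ belong to $L^2(Q_T)$, then
\[
\cI(z)\le\tfrac14\|g\|^2+\tfrac14\|h\|^2+a([0,T)\times\T^3).
\]
\item If $z$ is energy-conserving, then $\cJ(z)\le\cI(z)$ and
\[
\lim_{r\to0}\limsup_{\eps\to0}\eps\log\P\bigl(d(z^\eps,z)<r\bigr)\le-\cJ(z).
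\]
\item If $z$ is energy-conserving and $\vt$ is bounded, then $\cI(z)=\cJ(z)$ and
\[
\lim_{r\to0}\liminf_{\eps\to0}\eps\log\P\bigl(d(z^\eps,z)<r\bigr)=\lim_{r\to0}\limsup_{\eps\to0}\eps\log\P\bigl(d(z^\eps,z)<r\bigr)=-\cJ(z).
\]
\end{enumerate}
\end{theorem}

In (a) and (c), the velocity need not satisfy a Serrin-type condition, nor a balance of kinetic energy.

\subsection{Proof of the formula}

\begin{proof}[Proof of Theorem \ref{thm:id}(a)]
Write \eqref{ent} as $\partial_ts\ge\Delta s-\nabla\cdot h+P-a$, where
\[
P=-u\cdot\nabla s+|\nabla s|^2-h\cdot\nabla s+|w|^2-g:w\in L^1(Q_T).
\]
The inequality extends to negative times if we put $s=s_0$, $h=\nabla s_0$ and $P=a=0$ there. Let a bar denote convolution with $\eta_\ell$ in space, and with a smooth probability density supported in $(\varrho,2\varrho)$ in time. Here $\varrho=\varrho(\ell)\to0$. Fix $\kappa>0$ and put
\[
\Theta=e^{\bar s}+\kappa,\qquad G=(\sqrt\vt\,g)_\ell,\qquad H=e^{\bar s}\bar h,\qquad Y=(u_0)_\ell-u_0 .
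\]
Since $\nabla u\in L^2$, \eqref{var2} gives $\iint\var_\ell u\lesssim\ell^2$. For small $\ell$, conditions (i) and (ii) of Theorem \ref{thm:cg} hold, and $\Theta(0)\ge\vt_0$.

By (ii), $t\mapsto\int|u_\ell|^2$ is continuous, and this persists when $u$ is extended by $u_0$ to negative times. By Jensen's inequality, $\int e^{\bar s(t)}$ is at most a time average of $E_0-\frac12\int|u_\ell|^2$ over $(t-2\varrho,t)$. If $\varrho(\ell)$ is small enough, the energy of $(u_\ell,\sqrt{2\Theta})$ is therefore at most $E_0+2\kappa$.

By the chain rule, the heat source satisfies
\[
\frac f\Theta\ge-\bar a+\frac{e^{\bar s}}\Theta\bigl(\bar P+u_\ell\cdot\nabla\bar s-|\nabla\bar s|^2+\bar h\cdot\nabla\bar s\bigr)-\frac{(Du_\ell-G):Du_\ell}\Theta .
\]
As $\ell\to0$, the fields $u_\ell$, $Du_\ell$, $G$, $\bar s$, $\nabla\bar s$ and $\bar h$ converge strongly in $L^2(Q_T)$, and $\bar P\to P$ in $L^1(Q_T)$. Hence the second term on the right and the subtracted fraction converge in $L^1$ to the same limit, namely $\vt(|w|^2-g:w)/(\vt+\kappa)$. So (iii) holds with a defect of the form $\bar a+o_{L^1}(1)$, and the cost is at most
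\[
\tfrac14\|g\|^2+\tfrac14\|h\|^2+a([0,T)\times\T^3)+o(1).
\]
Also $\sqrt{2\Theta}\to\sqrt{2\vt+2\kappa}$ in $L^1$. Now let $\kappa\to0$, with $\ell=\ell(\kappa)$ small enough, and apply Theorem \ref{thm:cg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:id}(b) and (c)]
Call the limit in (b) $-c$, and assume $c<\infty$. There are $\eps_j\to0$ such that $-\eps_j\log\P(d(z^{\eps_j},z)<1/j)\le c+o(1)$. We apply Lemma \ref{lem:cond} to these events and work under the resulting measures. Denote the controlled solutions by $z_j=(u_j,\psi_j)$ and the controls by $(g_j,h_j)$. Thus $\E\fc\le c+o(1)$.

\emph{Step 1 (The entropy inequality).}
Use Proposition \ref{prop:ren} with $\beta(r)=\log\frac12(r+1/j)^2$. Put
\[
s_j=\beta(\psi_j),\qquad w_j=\frac{\sqrt2\,Du_j}{\psi_j+1/j},\qquad\chi_j=\frac{\psi_j}{\psi_j+1/j},\qquad\Sigma_j=|\nabla s_j|^2+|w_j|^2 .
\]
Then $\nabla\chi_j=\frac12(1-\chi_j)\nabla s_j$ and $(\beta'(\psi_j)S)^2\lesssim1+\Sigma_j$. The square bracket in $\cD_t$ is at least
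\begin{equation}\label{bracket}
(1-C\iota)\Sigma_j-\tfrac12(1+\chi_j)\,h_j\cdot\nabla s_j-g_j:w_j-\nabla\cdot(\chi_jh_j)-C\iota .
\end{equation}
Take $\zeta=1$. Since $\int s_j(t)\le C$ by Jensen's inequality, we find
\begin{equation}\label{entbound}
\iint\Sigma_j+\sup_{t<T}\Bigl|\int s_j(t)\Bigr|\lesssim1+\fc+\cD^* .
\end{equation}
By \eqref{ren}, $\E(\cD^*)^2\lesssim\iota(1+\E\iint\Sigma_j)$. This is finite, because $\Sigma_j\lesssim jA$. It follows that $\E\iint\Sigma_j$ is bounded. Using \eqref{ren} again, $\cD^*\to0$ in probability for every $\zeta$.

\emph{Step 2 (Passage to the limit).}
Fix $\gamma>0$ and a countable dense family of nonnegative test functions in $C_c^\infty([0,T)\times\T^3)$. As in the proof of \eqref{UB}, the event $\{\fc\le c+\gamma\}$ has probability bounded away from zero. We can thus select one sample for each large $j$ such that $d(z_j,z)<1/j$, $\fc\le c+\gamma$ and $\sup_t\|N\|_{H^{-2}}\to0$. By a diagonal argument, we can also arrange that $\cD^*\to0$ for $\zeta=1$ and for each $\zeta$ in the family.

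As $z$ conserves energy, $\|z_j\|\le\|z\|$. Hence $z_j\to z$ strongly in $L^2(Q_T)$, and a.e.\ along a subsequence. By \eqref{entbound}, $s_j$ is bounded in $L^2_tH^1_x$. So $\psi>0$ a.e., $\chi_j\to1$ a.e., and $s_j\rightharpoonup\log\vt$ in $L^2_tH^1_x$. Along a further subsequence, $w_j\rightharpoonup Du/\sqrt\vt$ and $(g_j,h_j)\rightharpoonup(g,h)$ in $L^2$, and
\[
\tfrac14\bigl(|g_j|^2+|h_j|^2\bigr)\rightharpoonup\tfrac14\bigl(|g|^2+|h|^2\bigr)+a
\]
as measures on $\overline{Q_T}$. Here $a\ge0$, and the limit has mass at most $c+\gamma$.

The strong convergence of $z_j$ gives the first equation of \eqref{skel}. Up to the divergence and a term that vanishes in $L^1$, \eqref{bracket} is bounded below by
\[
\bigl|\nabla s_j-\tfrac14(1+\chi_j)h_j\bigr|^2+\bigl|w_j-\tfrac12g_j\bigr|^2-\tfrac14\bigl(|g_j|^2+|h_j|^2\bigr).
\]
The first two terms are weakly lower semicontinuous when integrated against $\zeta\ge0$. All remaining terms of $\cD_t$ converge, for $t$ beyond the support of $\zeta$. This yields \eqref{ent}. Thus $\cJ(z)\le c+\gamma$, which proves the estimate in (b). Comparison with \eqref{LB} gives $\cJ(z)\le\cI(z)$.

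If $\vt$ is bounded, then every admissible triple satisfies the hypotheses of (a), since $Du=\sqrt\vt\,w$. So $\cI(z)\le\cJ(z)$, and (c) follows from (b) and \eqref{LB}.
\end{proof}

\subsection{Consequences}
The first consequence is that thermal noise discards no Leray--Hopf solution at the exponential scale.

\begin{corollary}\label{cor:leray}
Let $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ be a weak solution of the Navier--Stokes equations $\partial_tu+\Pi\nabla\cdot(u\otimes u)=\frac12\Delta u$ with datum $u_0$. Assume that $\frac12\int|u(t)|^2+\int_0^t\!\int|Du|^2\le\frac12\int|u_0|^2$ for a.e.\ $t$. Then $\cI(u,\psi)=0$ for some $\psi$. In particular, for every $r>0$,
\[
\lim_{\eps\to0}\eps\log\P\bigl(\|u^\eps-u\|_{L^1(Q_T)}<r\bigr)=0 .
\]
\end{corollary}

\begin{proof}
Take smooth divergence-free fields $u_j\to u$ in $L^2_tH^1_x$. Solve
\[
\partial_t\vt_j+u_j\cdot\nabla\vt_j=\Delta\vt_j+|Du_j|^2,\qquad\vt_j(0)=\vt_0 .
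\]
Then $\vt_j\ge\min\vt_0$ and $\int\vt_j(t)=\int\vt_0+\int_0^t\!\int|Du_j|^2$. Equality holds in \eqref{ent} with $g=h=a=0$. As in the compactness argument of Section \ref{sec:4}, a subsequence of $\vt_j$ converges a.e.\ to some $\vt$, with $\log\vt_j\rightharpoonup\log\vt$ in $L^2_tH^1_x$. By Fatou's lemma and the energy inequality, $(u,\sqrt{2\vt})\in\X$. By lower semicontinuity, the triple $(0,0,0)$ is admissible. Apply Theorem \ref{thm:id}(a) and \eqref{LB}.
\end{proof}

The second consequence locates the point at which the Onsager--Machlup prediction breaks down. We consider the usual tilted dynamics, generated by smooth Lagrange multipliers $\varphi$ and $\phi$ for momentum and heat.

\begin{corollary}\label{cor:om}
Let $z$ be a smooth solution of \eqref{skel} with $z(0)=z_0$, $\vt>0$ and controls
\[
g=2\sqrt\vt\,(D\varphi-\phi\,Du),\qquad h=2\vt\nabla\phi,
\]
where $\varphi$ and $\phi$ are smooth and $\nabla\cdot\varphi=0$. Then $\cA(z)=\frac14\|\bg\|^2$. Moreover, $\cI(z)=\cA(z)$ if and only if
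\begin{equation}\label{crit}
\phi(t,y)-\phi(t,x)\le\frac1{\vt(t,x)}\qquad\text{for all }t\in[0,T]\text{ and }x,y\in\T^3 .
\end{equation}
Otherwise $\cI(z)<\cA(z)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:id}(c), $\cI(z)=\cJ(z)$. Let $(g',h',a)$ be admissible. Subtracting the equations for the two controls gives $\Pi\nabla\cdot(\sqrt\vt\,(g'-g))=0$ and, on $Q_T$,
\[
f:=\nabla\cdot\bigl(\vt(h'-h)\bigr)+\sqrt\vt\,(g'-g):Du\ \ge\ -\vt a .
\]
In particular, $f\in L^2_tH^{-1}_x$ has zero mean at almost every time. Expanding the square, we get
\begin{equation}\label{dual}
\tfrac14\|\bg'\|^2=\tfrac14\|\bg\|^2-\langle f,\phi\rangle+\tfrac14\|\bg'-\bg\|^2 .
\end{equation}
For the competitors in the definition of $\cA$ we have $f=0$, which proves the first claim.

If \eqref{crit} holds, then $\phi'=\max_y\phi(t,y)-\phi$ satisfies $0\le\phi'\le1/\vt$. Hence $-\langle f,\phi\rangle=\langle f,\phi'\rangle\ge-a(Q_T)$, and \eqref{dual} gives $\cJ(z)\ge\cA(z)$.

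If \eqref{crit} fails at $(t,x,y)$, take a smooth $f_0$ with zero spatial mean, whose negative part is concentrated near $(t,x)$ and whose positive part is concentrated near $(t,y)$. Then $\iint(f_0^-/\vt-\phi f_0)<0$. For $\lambda>0$, the triple $(g,\ h+\lambda\vt^{-1}\nabla\Delta^{-1}f_0,\ \lambda f_0^-/\vt)$ is admissible. By \eqref{dual}, its cost is less than $\cA(z)$ for small $\lambda$.
\end{proof}

\begin{remark}
Condition \eqref{crit} holds for all small tilts. It fails already for a fluid at rest. Take $u=0$ and $\vt=1+\frac12\sin(\omega t)\sin(2\pi x_1)$, with $\varphi=0$ and $\phi$ determined by $2\nabla\cdot(\vt^2\nabla\phi)=\Delta\vt-\partial_t\vt$. Up to a constant, $\phi(0,x)=\frac\omega{16\pi^2}\sin(2\pi x_1)$. So $\cI(z)<\cA(z)$ whenever $\omega>8\pi^2$, and this smooth fluctuation is exponentially more likely than the action predicts.
\end{remark}

\appendix
\section{A commutator estimate}

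\begin{lemma}\label{lem:comm}
Let $z=(u,\psi)\in W^{1,7/5}(\T^3)$ satisfy $\psi\ge0$ and $\cE(z)\le E_0$. Assume that $|\nabla\psi|^2+|Du|^2\le\psi A$ with $0\le A\in L^1(\T^3)$. For every $M\ge1$ there is $C_M$ such that, for $L\ge C_M$ and $\ell\le L^{-1/2}$,
\[
\frac1\ell\int_{\{\psi_\ell\le M\}}\bigl(|u|\psi1_{\{\psi>L\}}\bigr)_\ell\le C_M\Bigl(1+\int A\Bigr)^{1/2}\Bigl(\int_{\{\psi>L/4\}}A\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $v=(\sqrt\psi-\sqrt L/2)^+$ and $A'=A1_{\{\psi>L/4\}}$. Then
\[
\psi1_{\{\psi>L\}}\le4v^2,\qquad v^2\le\psi,\qquad|\nabla v|^2\le A' .
\]
Regard all functions as periodic on $\R^3$, and fix $x$ with $\psi_\ell(x)\le M$. For $n\ge1$, let $|\cdot|_{p,n}$ be the $L^p$-norm for the uniform probability measure on the ball $B_n=B(x,n\ell)$. Implicit constants may depend on $M$. The two-sided exponential bounds on $\eta$ and the energy bound give
\begin{equation}\label{shells}
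F_\ell(x)\lesssim\sum_{n\ge1}n^3e^{-n}|F|_{1,n}\quad\text{for }F\ge0,\qquad|\psi|_{1,n}\lesssim e^n,\qquad|\psi|_{2,n}\lesssim\ell^{-3/2}.
\end{equation}
For $L\ge C_M$, Markov's inequality shows that $v$ vanishes on half of $B_1$. It thus vanishes on at least a fraction $1/(2n^3)$ of $B_n$, and the Sobolev--Poincar\'e inequality yields
\begin{equation}\label{sob}
|v|_{6,n}\lesssim n^{3/2}\ell\,|A'|_{1,n}^{1/2}.
\end{equation}
By the Korn, Sobolev and H\"older inequalities,
\[
|u|_{3,n}\lesssim|u|_{2,n}+n\ell\,|Du|_{3/2,n}\lesssim|u|_{2,n}+n\ell\bigl(\sqrt L+|v|_{6,n}\bigr)|A|_{1,n}^{1/2}.
\]
We interpolate the $L^{3/2}$-norm in two ways, between $L^1$ and $L^3$ and between $L^1$ and $L^2$. With \eqref{shells}, this gives
\[
|v^2|_{3/2,n}\le\min\bigl\{|\psi|_{1,n}^{1/2}|v|_{6,n},\ |\psi|_{1,n}^{1/3}|\psi|_{2,n}^{2/3}\bigr\}\lesssim e^{n/2}\min\bigl\{|v|_{6,n},\ \ell^{-1}\bigr\}.
\]
Multiply the last two estimates. Use the second entry of the minimum for the term of $|u|_{3,n}$ that contains $|v|_{6,n}$, and the first entry for the others. Since $\ell\sqrt L\le1$, we obtain from \eqref{sob} that
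\[
\bigl||u|v^2\bigr|_{1,n}\lesssim ne^{n/2}\bigl(|u|_{2,n}+|A|_{1,n}^{1/2}\bigr)|v|_{6,n}\lesssim\ell\,n^{5/2}e^{n/2}\bigl(|u|_{2,n}+|A|_{1,n}^{1/2}\bigr)|A'|_{1,n}^{1/2}.
\]
Insert this into the first bound of \eqref{shells} and integrate in $x$. The claim follows from the Cauchy--Schwarz inequality, because $\int|F|_{1,n}\,\d x=\int|F|$ and $\sum_nn^{11/2}e^{-n/2}<\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D.~Albritton, E.~Bru\'e and M.~Colombo. Non-uniqueness of Leray solutions of the forced Navier--Stokes equations. \emph{Ann. of Math.} 196 (2022), 415--455.

\bibitem{BBBC} G.~Basile, D.~Benedetto, L.~Bertini and E.~Caglioti. Asymptotic probability of energy increasing solutions to the homogeneous Boltzmann equation. arXiv:2202.07311.

\bibitem{BBMN} G.~Bellettini, L.~Bertini, M.~Mariani and M.~Novaga. $\Gamma$-entropy cost for scalar conservation laws. \emph{Arch. Ration. Mech. Anal.} 195 (2010), 261--309.

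\bibitem{MFT} L.~Bertini, A.~De Sole, D.~Gabrielli, G.~Jona-Lasinio and C.~Landim. Macroscopic fluctuation theory. \emph{Rev. Mod. Phys.} 87 (2015), 593--636.

\bibitem{BGL} L.~Bertini, D.~Gabrielli and J.~L.~Lebowitz. Large deviations for a stochastic model of heat flow. \emph{J. Stat. Phys.} 121 (2005), 843--885.

\bibitem{BG} L.~Boccardo and T.~Gallou\"et. Non-linear elliptic and parabolic equations involving measure data. \emph{J. Funct. Anal.} 87 (1989), 149--169.

\bibitem{CM} D.~Cioranescu and F.~Murat. A strange term coming from nowhere. In \emph{Topics in the Mathematical Modelling of Composite Materials}, Birkh\"auser, 1997, 45--93.

\bibitem{CET} P.~Constantin, W.~E and E.~S.~Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} 165 (1994), 207--209.

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989), 511--547.

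\bibitem{ED} G.~L.~Eyink and T.~D.~Drivas. Cascades and dissipative anomalies in compressible fluid turbulence. \emph{Phys. Rev. X} 8 (2018), 011022.

\bibitem{FG} B.~Fehrman and B.~Gess. Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift. \emph{Invent. Math.} 234 (2023), 573--636.

\bibitem{GHW} B.~Gess, D.~Heydecker and Z.~Wu. Landau--Lifshitz--Navier--Stokes equations: large deviations and relationship to the energy equality. arXiv:2311.02223.

\bibitem{GSW} B.~Gess, M.~Sauerbrey and Z.~Wu. The incompressible Navier--Stokes--Fourier system with thermal noise. arXiv:2603.26307.

\bibitem{HeyKac} D.~Heydecker. Large deviations of Kac's conservative particle system and energy non-conserving solutions to the Boltzmann equation: a counterexample to the predicted rate function. arXiv:2103.14550.

\bibitem{Hey} D.~Heydecker. Pathological large deviations of the KMP process in dimension $d\ge2$. arXiv:2605.26652.

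\bibitem{HQSZ} T.~Y.~Hou, X.~Qin, P.~Song and W.~Zhang. A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations. arXiv:2611.06117.

\bibitem{Leo} C.~L\'eonard. Girsanov theory under a finite entropy condition. In \emph{S\'eminaire de Probabilit\'es XLIV}, Lecture Notes in Math. 2046, Springer, 2012, 429--465.

\bibitem{Mar} M.~Mariani. Large deviations principles for stochastic scalar conservation laws. \emph{Probab. Theory Related Fields} 147 (2010), 607--648.

\bibitem{QY} J.~Quastel and H.-T.~Yau. Lattice gases, large deviations, and the incompressible Navier--Stokes equations. \emph{Ann. of Math.} 148 (1998), 51--108.

\bibitem{Sim} J.~Simon. Compact sets in the space $L^p(0,T;B)$. \emph{Ann. Mat. Pura Appl.} 146 (1987), 65--96.

\end{thebibliography}

\end{document}
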